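# Harmonic measure and the KPZ relation for uniform triangulations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the dimension of harmonic measure in the uniform infinite planar triangulation, viewed as a Riemann surface made of equilateral triangles. The hull of radius $r$ has $r^{2+o(1)}$ boundary edges. We prove that Brownian motion from infinity hits it at an edge of harmonic measure $r^{-6/5+o(1)}$.

For the uniform half-plane triangulation we find the decay exponent of every positive moment of the conformal length of a boundary edge. Up to order two these exponents obey the Knizhnik–Polyakov–Zamolodchikov relation. The proofs do not use convergence to Liouville quantum gravity.

## 1 Introduction and main results

Consider probability measures $\omega_m$ on sets of $m$ points. A point $x$ drawn from $\omega_m$ often satisfies
$$\omega_m(x)=m^{-\alpha+o(1)}.$$
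The exponent $\alpha$ is then called the dimension of these measures. For harmonic measure on a rough boundary one expects $\alpha<1$. In the plane this phenomenon is governed by Makarov's theorem [18] and its lattice version [14]. For balls in critical random trees, Curien and Le Gall [6] found $\alpha\approx0.78$.

We solve the corresponding problem for uniform triangulations and obtain $\alpha=3/5$. Our triangulations may have multiple edges but no loops. Making every face a unit equilateral triangle turns a triangulation into a Riemann surface. Harmonic measure always refers to Brownian motion on this surface.

### 1.1 Harmonic measure of balls

The uniform infinite planar triangulation (UIPT) of [3] is conformally equivalent to the plane [10]. Hence the UIPT of the $m$-gon is a punctured disc. Let $\omega(e)$ be the probability that Brownian motion started at the puncture exits through the boundary edge $e$.

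**Theorem 1.1.** *Given the UIPT of the $m$-gon, let $\mathbf e$ be an edge drawn from $\omega$. Then*
$$\lim_{m\to+\infty}\frac{\log\omega(\mathbf e)}{\log m}=-\frac35\qquad\text{in probability.}$$

The hull of radius $r$ in the UIPT is the ball of radius $r$ with its finite holes filled in. Its perimeter $m$ is $r^{2+o(1)}$ in probability. Given the hull, its complement is the UIPT of the $m$-gon [1, 7]. This gives the following consequence.

**Corollary 1.2.** *Let $\epsilon>0$. With probability tending to $1$, the harmonic measure from infinity of the hull of radius $r$ gives mass at least $1-\epsilon$ to some set of at most $r^{6/5+\epsilon}$ edges, and mass at most $\epsilon$ to every set of at most $r^{6/5-\epsilon}$ edges.*

### 1.2 The KPZ relation in the half-plane

The uniform infinite half-plane triangulation (UIHPT) is conformally equivalent to the upper half-plane $\mathbb H$ (see Corollary 2.6). Let $\cdots<X_{-1}<X_0=0<X_1<\cdots$ be the images of its boundary vertices. They are defined up to a common factor. We set
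$$U(q):=\frac{\sqrt{24q+1}-1}{4},\qquad\text{so that}\qquad q=\frac23U(q)^2+\frac13U(q).\tag{1.1}$$

**Theorem 1.3.** *For every $q\ge0$,*
$$\lim_{n\to+\infty}\frac{\log\mathbb E[(X_1/X_n)^q]}{\log n}=-\min\Big(U(q),\frac32\Big).$$

**Remark 1.4.** The second identity in (1.1) is the KPZ relation for $\gamma=\sqrt{8/3}$. We have $U(1)=1$, $U'(1)=3/5$ and $U(2)=3/2$. For $q>2$ the exponent is produced by a single triangle joining the root edge to a distant boundary vertex.

### 1.3 Related works and motivations

The KPZ relation was predicted in [13] and proved for Liouville measures in [9, 20]. Uniformized random maps are conjectured to converge to these measures [9], and our exponents are the ones this conjecture suggests.

Convergence theorems exist for other embeddings or other maps. Examples are the Cardy embedding of uniform triangulations [12], the Tutte embedding of mated-CRT maps [11], and random walk on FK–Ising maps [19]. Holden and Yu have also studied uniformization in ergodic scale-free environments. Such theorems describe macroscopic sets, whereas ours concern a single edge.

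The closest work is that of Curien [5], who explored the uniformized UIHPT along $\mathrm{SLE}_6$. Under an unproved assumption on this exploration, he showed that subsequential limits of the boundary length measure have dimension $1/3$. This corresponds to the slope $U'(0)=3$. We take from [5] the idea of comparing the conformal and combinatorial descriptions of one exploration. Peeling along a random path goes back to [4]. We never need to locate the tip of the exploration on the boundary, so no such assumption arises.

We use the Brownian intersection exponents of [15, 16, 17]. Duplantier [8] explained their form by the additivity of exponents when a random surface is cut along a Brownian path. Our argument makes a version of that reasoning rigorous on triangulations and runs it in the opposite direction.

### 1.4 Organization of the paper

Section 2 gathers the tools. In Section 3 we cut the UIHPT along Brownian excursions and bound small moments. Such a cut reveals whole triangles, which are thicker than the paths. Section 4 shows that this thickening is harmless. Theorem 1.3 is proved in Section 5 and Theorem 1.1 in Section 6. Section 7 lists open questions.

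## 2 Preliminaries and Technical Results

Constants $c,C>0$ may change from line to line and depend on fixed parameters.

### 2.1 Brownian excursions

Let $\Omega$ be conformally equivalent to a disc. Its boundary arcs are understood as arcs of prime ends. We normalize the Brownian excursion measure so that in $\mathbb H$ the endpoints have intensity $dx\,dy/(x-y)^2$. This measure is conformally invariant and reversible.

We write $\mathcal E_\Omega(A,K)$ for the mass of excursions that start in the boundary set $A$ and meet $K$. If the boundary consists of four consecutive arcs $I,B,J,A$, integration gives
$$\chi_\Omega(I,J):=1-e^{-\mathcal E_\Omega(I,J)}=e^{-\mathcal E_\Omega(A,B)},\qquad \chi_{\mathbb H}([0,a],[b,\infty))=a/b.\tag{2.1}$$
The function $\chi$ is subadditive in $J$.

Suppose that $\Omega'\subset\Omega$ and that the two domains agree near $A$. The excursions from $A$ in $\Omega$, stopped on leaving $\Omega'$, are then the excursions from $A$ in $\Omega'$. In particular, for two common arcs, $\mathcal E$ and $\chi$ increase with the domain.

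*Strip coordinates for $A$* map $\Omega$ to $\mathbb R\times(0,\pi)$ and $A$ to the whole top line. For a bottom interval $B$, the mass $\mathcal E(A,B)$ is then its length.

A *$p$-cloud from $B$* is a Poisson process of excursions starting in $B$, with $p$ times the excursion measure as intensity. Its excursions that also end in $B$ form the *closed $p$-cloud on $B$*. We set $\sigma(p,q):=\frac43U(p)U(q)$, so that
$$U\big(p+q+\sigma(p,q)\big)=U(p)+U(q).\tag{2.2}$$
A filled closed $p$-cloud is a one-sided restriction sample of exponent $p$. We use two known properties of these samples; see [15, 16, 17] and the surveys [21, 22].

**Fact 2.1.**

1. *In $\mathbb H$, the region to the left of a Brownian excursion from $0$ to $\infty$ has the same law as the region to the left of a closed $1$-cloud on $[0,\infty)$.*
2. *Take a closed $q$-cloud on $(-\infty,0]$ and an independent closed $p$-cloud on $[1,\infty)$. They do not meet in $\{|z|\le R\}$ with probability $R^{-\sigma(p,q)+o(1)}$ as $R\to\infty$.*

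**Lemma 2.2.** *A closed $q$-cloud on $A$ and an independent closed $p$-cloud on $B$ are disjoint with probability $e^{-(\sigma(p,q)+o(1))\mathcal E(A,B)}$ as $\mathcal E(A,B)\to\infty$.*

*Proof.* Take $A=(-\infty,0]$ and $B=[1,R]$, and complete the cloud on $B$ to a closed cloud on $[1,\infty)$. The added excursions are independent of the rest and avoid $\{|z|\le R/2\}$ with probability at least $c$. This gives the upper bound.

The cloud on $B$ stays in $\{|z|\le2R\}$ with probability at least $c$. This event and the event of Fact 2.1(2) at radius $2R$ are both decreasing, so the Harris–FKG inequality gives the lower bound. ∎

Next we freeze a cloud and estimate the mass of the excursions hitting it. Let
$$\lambda(p):=1+4U(p)=3/U'(p).$$

**Lemma 2.3.** *Let $p,\delta>0$.*

1. *Let $K$ be the closure of the union of a $p$-cloud from $B$, conditioned to have no excursion ending in $A$. There is $C$, independent of $A$ and $B$, such that with probability at least $1-\delta$,*
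$$\mathcal E(A,K)\le(\lambda(p)+\delta)\,\mathcal E(A,B)+C.$$
2. *Let $K$ be a Brownian path in the unit disc $\mathbb D$, from $0$ to its exit point $\xi$. There is an a.s. finite $C$ such that for all $r\le1$,*
$$\mathcal E\big(\{w\in\partial\mathbb D:|w-\xi|\ge r\},K\big)\le(10+\delta)\log(1/r)+C.$$

*Proof.* We use strip coordinates for $A$. Let $K_\infty$ be the union of the bottom line and a closed $p$-cloud on it. Let $\eta_j$ be the mass of top-to-top excursions that start above $[j,j+1]$ and hit $K_\infty$. The sequence $(\eta_j)$ is stationary and ergodic.

Fix an integer $R$ and put $I_j=[jR,(j+1)R]$. Let $\eta^R_j$ be the mass of top-to-top excursions that start above $I_j$ and hit the closed cloud on $I_j$. These variables are i.i.d. Lemma 2.2 with $B=[0,kR]$ gives
$$\big(\mathbb Ee^{-q\eta_0^R}\big)^k\ge e^{-(\sigma(p,q)+o(1))kR}.$$
Letting $k\to\infty$ and then $q\to0$, we get $\mathbb E\eta_0^R\le4U(p)R$. Letting $R\to\infty$ gives $\mathbb E\eta_0\le4U(p)$ by monotone convergence.

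Top-to-bottom excursions add mass one per unit length. By the ergodic theorem, a.s. as $t\to\infty$,
$$\mathcal E\big([0,t]+i\pi,K_\infty\big)\le(\lambda(p)+o(1))\,t.\tag{2.3}$$

For the first point take $B=[0,t]$. Then $K$ is formed by the excursions of $K_\infty$ starting in $B$. The union of those starting in $[0,\infty)$ is bounded to the left, and its part in $\{\operatorname{Re}z\le1\}$ is at positive distance from the top. So it is hit by an a.s. finite mass of excursions from above $(-\infty,0]$. The symmetric bound at the right end has a law independent of $t$. Together with (2.3) this proves the first point.

For the second point, map $\mathbb D$ to the strip so that $0$, $\xi$ and $-\xi$ go to $i\pi/2$, $+\infty$ and $-\infty$. The path becomes Brownian motion conditioned to go to $+\infty$. After it hits $\{\operatorname{Re}z=1\}$, its law is absolutely continuous with respect to that of the corresponding part of an excursion from $-\infty$ to $+\infty$. By Fact 2.1(1), this part satisfies (2.3) from each side, with $\lambda(1)=5$. The initial part of the path contributes a finite mass, and so do the excursions starting in $\{\operatorname{Re}z\le0\}$. Finally, $|w-\xi|\ge r$ implies $\operatorname{Re}z\le\log(1/r)+C$. ∎

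### 2.2 Peeling

We use three families of laws.

- $\mathbf P_m$ is the Boltzmann law on finite triangulations of the $m$-gon, with weight $2/27$ per inner vertex.
- $\mathbf P_\infty$ is the law of the UIHPT.
- $\mathbf P_m^\circ$ is the law of the UIPT of the $m$-gon.

Boundary vertices are labelled by consecutive integers. All these laws are invariant under shifting and reflecting the labels.

Peeling a boundary edge means revealing its triangle. The third vertex is either new or lies $k\ge1$ steps away on the boundary. In the second case we speak of a *jump* of size $k$, which swallows a hole of perimeter $k+1$. Put
$$z(m):=\frac{\Gamma(m-3/2)}{\Gamma(m+1)}\asymp m^{-5/2},\qquad h(m):=\frac{\Gamma(m-1/2)}{\Gamma(m-1)}\asymp m^{1/2}.$$

**Fact 2.4** ([1, 2, 3, 7]).

1. *Under $\mathbf P_\infty$ the third vertex is new with probability $2/3$. A jump of size $k$ to a given side has probability $\nu_k\asymp k^{-5/2}$, where $\sum\nu_k=1/6$ and $\sum k\nu_k=1/3$. The swallowed hole is Boltzmann, the remainder is a UIHPT, and the two are independent.*
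2. *Under $\mathbf P_m$ and $\mathbf P^\circ_m$ the same holds, with a remainder of law $\mathbf P_{m'}$ and $\mathbf P^\circ_{m'}$ respectively, where $m'$ is the new perimeter. The probabilities are multiplied by $z(m')/z(m)$ and $h(m')/h(m)$ respectively. A Boltzmann $2$-gon reduces to one edge with probability $8/9$.*
3. *Let $\mathfrak a$ be a finite triangulated annulus with boundary lengths $m,m'$ and with $k$ vertices off the first boundary. Under $\mathbf P^\circ_m$ it appears along the boundary with probability $(2/27)^k9^{m'-m}h(m')/h(m)$, and the remainder then has law $\mathbf P^\circ_{m'}$.*
4. *Under $\mathbf P_m^\circ$, every peeling procedure eventually removes each boundary edge.*

Along a peeling of the UIHPT, the net change of boundary length is thus a centred random walk whose upward steps equal $1$. The function $h$ is harmonic for this walk killed below $2$. Hence for $2\le a\le b$,
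$$\mathbb P_a(\text{the walk reaches }b\text{ before going below }2)=\frac{h(a)}{h(b)}\ge1-C\,\frac{b-a}{a}.\tag{2.4}$$

**Lemma 2.5.** *Let $m$ be large and let $\Gamma$ be a boundary arc of the UIHPT with at most $3m/4$ edges. There is a peeling procedure which, with probability at least $c$, cuts out a polygon having $\Gamma$ on its boundary and conditional law $\mathbf P_m$.*

*Proof.* Repeatedly peel the edge at distance $\lfloor m/10\rfloor$ to the left of $\Gamma$, until an edge of $\Gamma$ is swallowed. With probability at least $c$ the last hole has perimeter in $[0.98m,m]$, and it then contains $\Gamma$.

In this hole, peel in the middle of the arc complementary to $\Gamma$. By Fact 2.4(2) and (2.4), the perimeter reaches $m$ before going below $0.96m$ with probability at least $c$. The jumps made on the way are too small to reach $\Gamma$. ∎

**Corollary 2.6.** *The UIHPT is conformally equivalent to $\mathbb H$, with its boundary mapped onto $\mathbb R$. Set*
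$$f_q(i,n):=\mathbb E[(X_i/X_n)^q].$$
*Let $I$ be an arc of $i$ edges, and let $J$ be an arc separated from $I$ by at least $n\ge i$ edges on each side. Then for all $m\le\infty$,*
$$\mathbf E_m[\chi(I,J)^q]\le Cf_q(i,i+n).\tag{2.5}$$

*Proof.* Apply Lemma 2.5 repeatedly. Each time, let $\Gamma$ consist of three arcs of $m/4$ edges, the middle one covering the root and everything revealed earlier. On success we obtain a quadrilateral with four equal sides. By rotation invariance, the curves joining its two lateral sides have modulus at least $1$ with probability at least $1/2$.

These quadrilaterals are disjoint. So the crosscuts separating the root from infinity a.s. have infinite modulus, which proves the first claim.

For (2.5), split $J$ into two parts at the point opposite to $I$ (at infinity if $m=\infty$). For large finite $m$, each part lies with $I$ in an arc of at most $3m/4$ edges. Now use subadditivity, Lemma 2.5, monotonicity in the domain and (2.1). Bounded values of $m$ only affect $C$. ∎

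We abbreviate $f_q(n):=f_q(1,n)$. Shift and reflection invariance give
$$f_q(i,n+i-1)\le i^{q+1}f_q(n),\qquad f_1(n)\ge\frac1{2n}.\tag{2.6}$$
For the first bound, split $[0,i]$ into edges. For the second, note that the $2n$ ratios $(X_{k+1}-X_k)/X_{2n}$ sum to one and that each has mean at most $f_1(n)$.

**Lemma 2.7.** *Under each of our laws, the probability that some vertex within graph distance $2$ of a given boundary vertex has degree above $D$ is at most $Ce^{-cD}$.*

*Proof.* Peel around the given vertex. Any two consecutive steps close its last corner with probability at least $c$, so its degree has an exponential tail.

Continue by peeling around its neighbours. When a vertex first appears on a revealed triangle, its other corners lie in at most two unexplored polygons. Its degree therefore has an exponential tail, conditionally on the past. Unless some degree exceeds $D$, at most $(D+1)^2$ vertices appear. ∎

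**Lemma 2.8.** *Let $\mathbf T$ be a UIHPT. Remove the triangles with a vertex in $(-\infty,0]$, and the finite holes they enclose. There is an event $L$ of positive probability on which the remainder $\mathbf T^-$ has $[1,\infty)$ on its boundary. Given $L$, the map $\mathbf T^-$ rooted at vertex $1$ is a UIHPT.*

*Proof.* Always peel the edge just to the right of the rightmost remaining vertex of $(-\infty,0]$. The number of edges from that vertex to vertex $1$ is a random walk started at $1$, with drift $2/3-1/3>0$. Let $L$ be the event that it stays positive.

On $L$ the unexplored maps converge locally to $\mathbf T^-$. At each finite time the unexplored map is a UIHPT independent of the past, and we pass to the limit. ∎

## 3 Small moments

Let $\mathbf T$ be a UIHPT and take a $p$-cloud from $[i+1,n+1]$. Let $S$ be the event that it visits no triangle with a vertex in $(-\infty,0]$. On $L$ this means that no excursion hits the left boundary $A^-$ of $\mathbf T^-$. By (2.1),
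$$\mathbb P(S\cap L\mid\mathbf T)=1_L\,(X_i^-/X_n^-)^p,\qquad\mathbb P(S)\ge c f_p(i,n),\tag{3.1}$$
where $X^-$ refers to $\mathbf T^-$.

The cloud is bounded in $\mathbb H$, so it visits finitely many triangles. They include all triangles touching $[i+1,n+1]$, and they are connected through edges. On $S$, let $\mathbf T'$ be the infinite component of their complement. Its boundary consists of a half-line containing $(-\infty,1]$, a simple path of *new* edges, and another half-line.

**Lemma 3.1.** *On $S$, conditionally on the cloud and on the part of $\mathbf T$ outside $\mathbf T'$, the map $\mathbf T'$ is a UIHPT.*

*Proof.* Fix a possible value $\mathfrak a$ of the outside part. It is attained exactly when three conditions hold: $\mathbf T$ contains $\mathfrak a$, no excursion reaches a new edge, and every triangle of $\mathfrak a$ along a new edge is visited.

The last two conditions concern the cloud stopped on leaving $\mathfrak a$. Its law given $\mathbf T$ depends only on $\mathfrak a$. Given the first condition, the remainder is a UIHPT by Fact 2.4. ∎

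**Proposition 3.2.** *Let $\delta>0$ be small and $1\le i<n$. If $U(r)=2U(p)>0$, then*
$$f_p(i,n)^2\le Cf_r(2i+1,n+i+1)^{1-\delta}.\tag{3.2}$$
*Moreover,*
$$f_{1/3}(i,n)^2\le C(i/n)^{1-\delta}.\tag{3.3}$$

*Proof.* Add an independent $p$-cloud from $[-n,-i]$. Let $S'$ be the event that none of its excursions leaves $\mathbf T'$ to the right of vertex $0$. By Lemma 3.1 and reflection invariance, $\mathbb P(S'\mid S)=f_p(i,n)$. Hence
$$\mathbb P(S\cap S')\ge cf_p(i,n)^2.$$

On $S\cap S'$ three events occur:

- no excursion of the first cloud ends in $(-\infty,0]$;
- no excursion of the second cloud ends in $[0,\infty)$;
- the two closed clouds are disjoint.

Given $\mathbf T$, these events are independent. Put
$$a=X_{i+1}-X_{-i},\qquad u=X_{n+1}-X_{-i},\qquad v=X_{i+1}-X_{-n}.$$
The first two events have probabilities at most $(a/u)^p$ and $(a/v)^p$. For the two emitting arcs, $e^{-\mathcal E}=a(u+v-a)/(uv)\le a/u+a/v$. Lemma 2.2 and Jensen's inequality therefore give
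$$f_p(i,n)^2\le C(\mathbb EY)^{1-\delta},\qquad Y:=\Big(\frac au\Big)^p\Big(\frac av\Big)^p\Big(\frac au+\frac av\Big)^{\sigma(p,p)}.$$
By (2.2), $2p+\sigma(p,p)=r$. So $Y\le C(a/u)^r+C(a/v)^r$, which proves (3.2).

For $p=1/3$ we have $\sigma(p,p)=1/3$, and thus
$$Y\le a\,(u^{-1/3}v^{-2/3}+u^{-2/3}v^{-1/3}).$$
We may assume $n\ge2i+1$. Place $\lfloor n/(2i+1)\rfloor$ non-overlapping translates of $[-i,i+1]$ in $[0,n]$. If $x$ lies in the image of one of them, the corresponding variables satisfy $u\ge X_n-x$ and $v\ge x$. The translates of $Y$ therefore have sum at most
$$2\int_0^1x^{-1/3}(1-x)^{-2/3}\,dx<\infty.$$
Shift invariance gives $\mathbb EY\le Ci/n$. ∎

**Corollary 3.3.** *Let $\delta>0$. Let $A,I,B$ be consecutive arcs not covering the boundary, with $A$ and $B$ each at least $M\ge1$ times as long as $I$. For all $m\le\infty$,*
$$\mathbf P_m\big(\mathcal E(A,B)\le(3-\delta)\log M\big)\le CM^{-c}.$$

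*Proof.* We have $U(1/3)=1/2$. By induction, Proposition 3.2 gives $f_q(i,n)\le C(i/n)^{U(q)-\epsilon}$ for every $\epsilon>0$, whenever $U(q)=2^{-k}$ with $k\ge1$. Since $U(q)/q\to3$ as $q\to0$, we can arrange that $U(q)-\epsilon>(3-\delta)q$. Now apply (2.1), (2.5) and Markov's inequality. ∎

## 4 From visited triangles to Brownian paths

Corollary 3.3 shows that many excursions from the left boundary reach the visited triangles. We need them to reach the Brownian paths inside these triangles. We first show that no small set of edges matters, and then that only a small set of edges is conformally far from the paths.

For an edge or triangle $\tau$, let $V(\tau)$ be its $1/2$-neighbourhood in the flat metric. It lies in the union of the triangles sharing a vertex with $\tau$, and it meets no edge disjoint from $\tau$. If the vertices of $\tau$ have degree at most $D$, its flat area is at most $CD$.

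### 4.1 A few edges carry little mass

Fix $\delta>0$ and a large even integer $M$. Put $A_i=[-Mi,-i]$ and $B_i=[i,Mi]$. We call the scale $i$ *good* if
$$\mathcal E(A_i,B_i\setminus F)\ge(3-\delta)\log M$$
for every set $F$ of at most $(\log i)^5$ edges.

**Lemma 4.1.** *We have*
$$\lim_{M\to\infty}\ \limsup_{i\to\infty}\ \sup_{3Mi\le m\le\infty}\mathbf P_m(i\text{ is not good})=0.$$

*Proof.* Let $B^\circ=[2i,Mi/2]$ and $W=\mathcal E(A_i,B_i)$. We peel away $B^\circ$ and then restore the length of $B_i$. Assume first that $m=\infty$.

In the first phase we peel the edge just to the left of the leftmost remaining vertex of $B^\circ$, until none remains. Each jump to the right removes such a vertex. So this takes at most $10Mi$ steps, except with exponentially small probability.

The change of length is a centred walk. The distance from the peeled edge to the left end of $B_i$ is a walk with positive drift. The steps of both have a finite moment of order $7/5$. By the inequalities of Doob and von Bahr–Esseen, both stay within $i^{3/4}$ of their means, except with probability $Ci^{-1/20}$. In that case no jump leaves $B_i$.

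In the second phase we peel in the middle of the modified arc until the change of length returns to $0$. We apply (2.4) twice. The walk goes below $-i^{9/10}$ before reaching $i^{4/5}$ with probability at most $Ci^{-1/10}$. It reaches $i^{4/5}$ without visiting $(-\infty,0]$ with probability at most $Ci^{-1/40}$. Otherwise it passes through $0$, and again no jump leaves the arc.

Let $G$ be the event that both phases succeed. Then $\mathbb P(G^c)\le Ci^{-1/40}$. The same bound holds for finite $m$, because the factors $z(m')/z(m)$ multiply to $1$ on $G$.

On $G$, let $W'$ be the mass from $A_i$ to the modified arc in the remaining map. Then $W'\ge W$, and the law of $W'$ given $G$ is that of $W$. With $\phi(x)=\min(x,(\log i)^8+1)$ we obtain
$$\mathbb E[\phi(W')-\phi(W);G]\le\mathbb P(G^c)\sup\phi.$$
So with probability tending to $1$, the event $G$ holds and
$$W>(\log i)^8\qquad\text{or}\qquad W'-W\le i^{-1/100}.\tag{4.1}$$
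By Lemma 2.7 we may also assume that the vertices of $B_i$ have degree at most $D=(\log i)^2$.

Use strip coordinates for $A_i$. For an edge $e\subset B_i$, let $y_e\le\pi$ be the greatest height of $V(e)$. The vertical segment of height $y_e$ above any point of $e$ has flat length at least $1/2$ in $V(e)$. Applying the Cauchy–Schwarz inequality on each segment and integrating over $e$ gives
$$\mathcal E(A_i,e)\le CDy_e.\tag{4.2}$$

In the first case of (4.1), removing $(\log i)^5$ edges costs at most $C(\log i)^7$, so the scale is good.

In the second case, let $e\subset B^\circ$. The set $V(e)$ is connected and joins the bottom to height $y_e$. Top-to-top excursions therefore hit it with mass at least $cy_e^2$. Since $V(e)$ was peeled away, these excursions are counted in $W'$ but not in $W$. Thus $y_e\le Ci^{-1/200}$. By (4.2), removing $(\log i)^5$ edges changes $\mathcal E(A_i,B^\circ)$ by $o(1)$. Corollary 3.3, applied to $A_i$ and $B^\circ$ with $\delta/2$, completes the proof. ∎

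### 4.2 Fringes

Let $\mathbf T'$ be a triangulation with a boundary. An *$N$-fringe* of $\mathbf T'$ is a pair $(\Omega,\Theta)$ with the following properties.

- $\Omega$ is a simply connected domain in a larger triangulated surface. It contains the interior of $\mathbf T'$ and the open edges of $[1,N]$.
- The arc $[-N,-1]$ is a boundary arc of $\Omega$, near which $\Omega$ agrees with $\mathbf T'$. The set $\Theta$ is a boundary arc of $\Omega$ disjoint from it.
- For an edge $e\subset[1,N]$, let $\Delta_e$ be the triangle across $e$. Every point of the open edge is joined to $\Theta$ by a path in $\Omega\cap\Delta_e$.
- The vertices of these triangles have degree at most $(\log N)^2$.

**Proposition 4.2.** *Let $\epsilon>0$ and let $\mathbf T'$ have law $\mathbf P_m$. The following holds with probability tending to $1$ as $N\to\infty$, uniformly in $2N\le m\le\infty$. For every $N$-fringe $(\Omega,\Theta)$ and every edge $e_0$,*
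$$\mathcal E_\Omega([-N,-1]\setminus e_0,\Theta)\ge(3-\epsilon)\log N.$$

*Proof.* Fix a small $\delta$ and consider the scales $i=M^k$ in $[N^\delta,N/(2M)]$. By Lemma 4.1, for $M$ large and then $N$ large, each is good with probability at least $1-\delta^2$. So with probability at least $1-\delta$, a proportion at least $1-\delta$ of them are good.

Fix a good scale $i$ and a fringe, and put $W=\mathcal E_\Omega(A_i,\Theta)$. We claim that, with an absolute constant $C$,
$$W+2\ge(1-C\delta)(3-\delta)\log M.\tag{4.3}$$
We may assume $W\le3\log M$. Use strip coordinates for $A_i$ in $\Omega$, so that $\Theta=[0,W]$. Let $F$ be the set of edges of $B_i$ having a point at distance more than $\delta$ from $\Theta$. Put $D=(\log N)^2$.

Let $e\in F$. Some path in $\Delta_e$ starts at a point $x\in\Theta$ and goes to distance $\delta$ from $x$. Hence each half-circle about $x$ of radius $r\in(\delta/2,\delta)$ meets $\Delta_e$. Let $\ell(r)$ be the Euclidean length of its part in $V(\Delta_e)$.

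Either this part is the whole half-circle, so that $\ell(r)\ge\delta$, or it has flat length at least $1/2$. In the second case Cauchy–Schwarz gives $1/\ell(r)\le4\int\varrho^2$, where $\varrho$ is the density of the flat metric and the integral runs over this part. Integrating in $r$ and using Cauchy–Schwarz again,
$$\int_{\delta/2}^\delta\frac{dr}{\ell(r)}\le CD,\qquad\int_{\delta/2}^\delta\ell(r)\,dr\ge\frac{c\delta^2}{D}.$$
Thus $V(\Delta_e)$ covers area at least $c\delta^2/D$ in the $\delta$-neighbourhood of $\Theta$. That neighbourhood has area at most $(W+2)\delta$, and each of its points is covered for at most $9D$ edges $e$. Consequently, for large $N$,
$$|F|\le CD^2(W+2)/\delta\le(\log i)^5.$$

Since $i$ is good, the excursions from $A_i$ that leave $\mathbf T'$ through $B_i\setminus F$ have mass at least $(3-\delta)\log M$. At that moment they are within $\delta$ of $\Theta$. They then end in $[-1,W+1]$ with probability at least $1-C\delta$. This proves (4.3).

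Sum (4.3) over the good scales, omitting the one with $e_0\subset A_i$ if there is one. For large $M$ and $N$ the sum is at least $(3-C\delta)\log N$. As $\delta$ is arbitrary, the proposition follows. ∎

## 5 Proof of Theorem 1.3

We use the cloud of Section 3 with $i=1$, emitted from $[2,n+1]$. On $S$, the new edges form a path from vertex $1$ to a vertex beyond $n+1$. Let $\ell$ be its length.

**Lemma 5.1.** *For $2\le N<n$,*
$$\mathbb P(S,\ \ell\le N)\le C(N/n)^{3/2}f_p(N).$$

*Proof.* Let $Y$ count the $a\in[N,2N)$ for which the triangle on $[-a-1,-a]$ has its third vertex in $[n+1,\infty)$. On $S\cap\{\ell\le N\}$, any jump to the right of size at least $3N$ in $\mathbf T'$ has this property. By Lemma 3.1,
$$\mathbb E[Y;S]\ge cN^{-1/2}\,\mathbb P(S,\ \ell\le N).$$

Now condition in $\mathbf T$ on the third vertex being $b\ge n+1$. This has probability $\nu_{a+b}$, and the swallowed polygon is Boltzmann. On $S$, no excursion within this polygon goes from $[2,N+2]$ to $[-N,0]$. By (2.1), (2.5) and (2.6), this has conditional probability at most $Cf_p(N)$. Summing over $a$ and $b$ gives $\mathbb E[Y;S]\le CNn^{-3/2}f_p(N)$. ∎

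**Proposition 5.2.** *Let $0<s\le p$, $\beta\in(0,1)$ and $N=\lfloor n^\beta\rfloor$. Suppose that along some sequence $n\to\infty$,*
$$(N/n)^{3/2}f_p(N)=o(f_p(n)).\tag{5.1}$$
*Then along this sequence*
$$f_{p-s}(n)\ge f_p(n)\,n^{s\beta U'(p)-o(1)}.$$

*Proof.* By (3.1) and (2.6),
$$cf_p(n)\le\mathbb P(S\cap L)\le\mathbb P(S)\le f_p(2,n+1)\le Cf_p(n).$$
Also $f_p(n)\ge n^{-C}$, by (2.6) and Jensen's inequality. Lemma 5.1 shows that $\ell>N$ with probability tending to $1$ given $S$.

We next bound the degrees of the vertices of the triangles across the first $N$ new edges. Put $D=(\log N)^2$. By Lemmas 3.1 and 2.7, their degrees within $\mathbf T'$ are at most $D/2$, except with conditional probability $CNe^{-cD}$.

Suppose that a vertex of some $\Delta_e$ has more than $D/2$ edges outside $\mathbf T'$. With conditional probability at least $cN^{-5/2}$, the triangle on $[0,1]$ joins vertex $0$ to the right endpoint of $e$. The vertex of large degree is then within distance $2$ of $0$. By Lemma 2.7, the supposed event has probability at most $CN^{5/2}e^{-cD}=o(\mathbb P(S))$.

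Let $K$ be the closure of the union of the cloud. Let $\Omega$ be the component of its complement containing the interior of $\mathbf T'$, and let $\Theta$ be the boundary arc of $\Omega$ along $K$. Each $\Delta_e$ meets $K$. So with conditional probability tending to $1$, the pair $(\Omega,\Theta)$ is an $N$-fringe of $\mathbf T'$ rooted at vertex $1$. Proposition 4.2 gives
$$\mathcal E_\Omega((-\infty,0],\Theta)\ge(3-\epsilon)\log N$$
with probability tending to $1$ given $S$, and hence also given $S\cap L$.

On $S\cap L$, every excursion from $\Theta$ to $(-\infty,0]$ crosses $A^-$. By reversibility, the same lower bound holds for $\mathcal E_{\mathbf T^-}(A^-,K)$.

Given $\mathbf T$ and $S\cap L$, the cloud has the law considered in Lemma 2.3(1), in the surface $\mathbf T^-$. Put $\tau=\log(X_n^-/X_1^-)$. With conditional probability at least $1/2$,
$$(\lambda(p)+\epsilon)\,\tau+C\ge(3-\epsilon)\log N.$$
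By (3.1), $f_{p-s}(n)/f_p(n)=\mathbb E[e^{s\tau}\mid S\cap L]$. Since $3/\lambda(p)=U'(p)$ and $\epsilon$ is arbitrary, the claim follows. ∎

*Proof of Theorem 1.3.* We begin with the upper bound on the moments. Let
$$\zeta(q):=\liminf_{n\to\infty}\frac{-\log f_q(n)}{\log n}.$$
This function is non-decreasing and $\zeta(0)=0$. If $\zeta(p)<3/2$, then (5.1) holds for every $\beta<1$ along a sequence attaining the lower limit at $p$. Hence
$$\zeta(p)-\zeta(p-s)\ge sU'(p).$$
If $\zeta(q)<3/2$, we sum this over a fine partition of $[0,q]$ and obtain $\zeta(q)\ge U(q)$. Therefore $\zeta\ge\min(U,3/2)$.

We turn to the lower bound for $q\le1$. From any sequence of integers, extract a subsequence along which $-\log f_q(n)/\log n$ converges for all $q\in[0,1]$. Write the limit as $U+\varphi$. It is concave and non-decreasing, so $\varphi$ is locally Lipschitz on $(0,1]$. We have just shown that $\varphi\ge0$, and (2.6) gives $\varphi(1)=0$.

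Since $U(p)\le1$, condition (5.1) holds for $0<\beta<1-2\varphi(p)$. Thus almost everywhere
$$U'+\varphi'\ge(1-2\varphi)U'.$$
This is trivial where $\varphi\ge1/2$. It follows that $\varphi e^{2U}$ is non-decreasing, and so $\varphi=0$ on $(0,1]$.

For $1<q\le2$, choose $p$ with $2U(p)=U(q)$. Then $p<1$, and the lower bound follows from (3.2) and (2.6).

Finally let $q>2$. With probability at least $cn^{-3/2}$, the triangle on $[0,1]$ has third vertex $b\ge n$, and its edge from $0$ to $b$ shares a triangle with $[b,b+1]$. The edges $[0,1]$ and $[b,b+1]$ are then opposite sides of a rhombus. By (2.1) and monotonicity, $X_1/X_n\ge c$. Hence $f_q(n)\ge cn^{-3/2}$. ∎

## 6 Proof of Theorem 1.1

We work under $\mathbf P_m^\circ$ and identify the surface with $\mathbb D\setminus\{0\}$. The theorem follows from Propositions 6.1 and 6.2.

**Proposition 6.1.** *For every $\epsilon>0$, we have $\mathbb P(\omega(\mathbf e)\le m^{-3/5-\epsilon})\to0$.*

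*Proof.* Fix a boundary edge $e$ and $q\in(0,1)$. Peel at the edge opposite to $e$ on the current boundary until $e$ is swallowed. Given the exploration, the hole containing $e$ is Boltzmann.

Let $d\ge0$ be the largest integer such that the $d$ edges on each side of $e$ in this hole belong to the original boundary. Let $J$ be the boundary of the hole without $e$ and these $2d$ edges.

By rotation invariance in $\mathbb D$, the excursions from $e$ that make a loop around $0$ have mass $c\,\omega(e)$. They must leave the hole through $J$. Thus $\omega(e)\le C\chi(e,J)$ when $d\ge1$, with $\chi$ computed in the hole. By (2.5),
$$\mathbb E[\omega(e)^q]\le C\,\mathbb Ef_q(d+1).\tag{6.1}$$

Let $m_*$ be the smallest perimeter during the exploration. By Fact 2.4(2) and (2.4), for $k\le m/2$,
$$\mathbb P(m_*\le k)\le1-\frac{h(m-k+1)}{h(m)}\le\frac{Ck}m.$$
In particular $\mathbb E[1/m_*]\le C(\log m)/m$.

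Consider a step at perimeter $k\ge16t$. Its third vertex is within $t$ of $e$ along the boundary with probability at most $Ctk^{-5/2}$. It swallows $e$ with probability at least $ck^{-3/2}$. Summing over the steps gives
$$\mathbb P(d<t)\le\mathbb P(m_*<16t)+Ct\,\mathbb E[1/m_*]\le\frac{Ct\log m}{m}.$$
Since $U(q)<1$, Theorem 1.3 and (6.1) yield $\mathbb E[\omega(e)^q]\le m^{-U(q)+o(1)}$. Therefore
$$\mathbb P(\omega(\mathbf e)\le m^{-3/5-\epsilon})\le m^{1-U(q)-(1-q)(3/5+\epsilon)+o(1)}.$$
The exponent is negative for $q$ close to $1$, because $U'(1)=3/5$. ∎

**Proposition 6.2.** *For every $\epsilon>0$, we have $\mathbb P(\omega(\mathbf e)\ge m^{-3/5+\epsilon})\to0$.*

*Proof.* Let $K$ be a Brownian path from $0$ to its exit point $\xi$, and let $\mathbf e$ be the edge containing $\xi$. Let $K_0$ be the part of $K$ up to its first hit of a triangle $\Delta$ having a boundary vertex.

The edge through which $\Delta$ is reached belongs to a visited triangle, so its endpoints are inner vertices. Hence $\Delta$ has exactly one boundary vertex $v$.

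Among the triangles other than $\Delta$ that $K_0$ does not visit, let $\mathbf T'$ be the component along the boundary. It is finite, because $K_0$ makes loops around $0$. The visited triangles and $\Delta$ are connected through edges, so $\mathbf T'$ becomes a polygon with simple boundary once $v$ is split into two copies. Its boundary consists of the $m$ original edges, two sides of $\Delta$, and some number $\ell$ of edges of visited triangles.

We first identify the law of $\mathbf T'$. The annulus $\mathbf T'\cup\Delta$ takes a given value exactly when two conditions hold. The map must contain that annulus. The Brownian motion in the remaining polygon must visit the triangle on each boundary edge, and exit through the edge of $\Delta$.

The second condition depends only on the remaining polygon. By Fact 2.4(3), given $v$, this polygon and $K_0$, the map $\mathbf T'$ is Boltzmann conditioned to have no edge between the two copies of $v$.

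This conditioning has probability at least $1/2$. Indeed, an edge between two non-adjacent boundary vertices excludes the edge obtained by shifting both labels by one, and the two are equally likely.

Fix a small $\delta$ and put $N=\lfloor m^{1-\delta}\rfloor$. We show that $\ell>N$ with high probability. Let $Y$ count the boundary edges whose triangle leaves infinity in a hole of perimeter at most $3N$. By Fact 2.4(2),
$$\mathbb EY\le2m\sum_{j=2}^{3N}\nu_{m-j}\frac{h(j)}{h(m)}\le CN^{3/2}m^{-2}.$$

Suppose that $\ell\le N$, and take the $a$-th original edge from one copy of $v$, where $N\le a<2N$. In $\mathbf T'$, its triangle jumps to an original vertex at distance between $1$ and $N$ from the other copy with probability at least $cN^{-3/2}$. The conditioning costs at most a factor $2$, by the shifting argument inside the swallowed hole. Each such edge is counted by $Y$. Hence
$$\mathbb P(\ell\le N)\le CN^{1/2}\,\mathbb EY\le C(N/m)^2.$$

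The degrees are bounded as in Proposition 5.2. Consider the first $N$ non-original edges from either copy of $v$, and put $D=(\log N)^2$. Lemma 2.7 bounds the degrees within $\mathbf T'$. A vertex with more than $D/2$ edges outside $\mathbf T'$ is brought within distance $2$ of the original boundary by one jump, of conditional probability at least $cN^{-5/2}$. The total failure probability is therefore at most $CmN^{5/2}e^{-cD}=o(1)$.

Join the tip of $K_0$ to $v$ by a segment in $\Delta$. Let $\Omega$ be the component of the complement of $K_0$ and this segment that contains the interior of $\mathbf T'$. Let $\Theta$ be its boundary arc along $K_0$. With probability tending to $1$, the pair $(\Omega,\Theta)$ is an $N$-fringe of $\mathbf T'$ at each copy of $v$.

Apply Proposition 4.2 at both copies, with $e_0=\mathbf e$. The two arcs of the original boundary are disjoint and $K_0\subset K$. So with probability tending to $1$,
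$$\mathcal E_{\mathbb D}(\partial\mathbb D\setminus\mathbf e,K)\ge2(3-\delta)\log N.\tag{6.2}$$

Given the map and $\mathbf e$, the point $\xi$ is uniform on an arc of length $2\pi\omega(\mathbf e)$. With probability tending to $1$, it is at distance at least $\omega(\mathbf e)/\log m$ from $\partial\mathbb D\setminus\mathbf e$. Lemma 2.3(2) and (6.2) now give
$$2(3-\delta)\log N\le(10+\delta)\log\frac{\log m}{\omega(\mathbf e)}+C,$$
where the law of $C$ does not depend on $m$. Taking $\delta$ small completes the proof. ∎

## 7 Discussion and Open Questions

- We expect Theorem 1.1 to hold for simple random walk as well. Our proof does not cover that case, because Lemmas 2.2 and 2.3 rely on exact conformal invariance.
- We have not proved convergence of the uniformized triangulation to Liouville quantum gravity. Our estimates identify exponents, but not limiting laws.
- Theorem 1.3 implies that $X_1/X_n\le n^{-3+o(1)}$ in probability. A matching lower bound would follow from extending the theorem to small negative $q$. Formula (1.1) suggests the range $q>-1/24$.
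- One may instead start Brownian motion at the root and stop it when it leaves the hull. We expect the exponent $6/5$ again. The hull is not a Boltzmann polygon, so our cutting argument does not apply to it directly.
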